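\documentclass{article}
\usepackage[a4paper,margin=22mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\diag}{diag}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Nm}{\mathbf{N}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\Ht}{\widetilde H}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
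\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title{A higher congruence subgroup property for $\SL_n$ over rings with infinitely many units}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By theorems of Bass--Milnor--Serre and Serre, the congruence kernel of $\SL_n$ is central over any ring of $S$-integers of a number field with infinitely many units. In particular, the adelic group acts trivially on the first cohomology of the congruence tower.

We show that it acts trivially on the cohomology with torsion coefficients in every degree below $2n-2$. The known results of this kind reach degree about $n/2$. When the unit group has rank one, our range consists of all degrees below the rank of the ambient semisimple group.

It follows that the non-Eisenstein mod $p$ cohomology of $\GL_n$ vanishes below degree $2n-2$ over every number field that is neither $\Q$ nor imaginary quadratic. This gives the vanishing conjecture of Calegari and Geraghty for $\PGL_3$ over real quadratic fields, for all primes, levels and weights.
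\end{abstract}

\section{Introduction}

Let $F$ be a number field, let $S$ be a finite set of places containing the infinite ones, and let $\cO$ be the ring of $S$-integers. Write $\Gamma(N)\subseteq\SL_n(\cO)$ for the principal congruence subgroup of level $N$. For any abelian group $A$, the adelic group $\SL_n(\A_F^S)$ acts on
\[
\Ht^i(A):=\varinjlim_N H^i(\Gamma(N),A).
\]
The congruence subgroup problem governs this action in degree one. If $A$ is finite, $\Ht^1(A)$ is the group of continuous homomorphisms from the congruence kernel to $A$. The centrality theorems of Bass--Milnor--Serre \cite{BMS} and Serre \cite{Serre} therefore show that the action on $\Ht^1(A)$ is trivial as soon as $1<(n-1)\#S$. The number $(n-1)\#S$ is the rank of $\prod_{v\in S}\SL_n(F_v)$, and it is natural to ask whether the action is trivial in every degree below the rank. For complex coefficients and rings of integers the answer is positive (see \cite{LiSun} and \cite{BaderSauer}). The proofs are analytic and give no information on torsion classes.

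For torsion coefficients, the known results come from homological stability. Building on work of Charney \cite{Charney}, Calegari and Emerton proved in \cite{CE} that, for $n$ large compared with $i$, the local groups act trivially on the cohomology of the corresponding congruence towers. They deduced that mod $p$ Hecke eigenclasses of degree $i$ have the eigenvalues of a one-dimensional representation when $n\geq 2i+6$. Iwasa's pro-stability theorem \cite{Iwasa} gives stability of the completed cohomology of $\SL_n(\Z)$ for $n\geq 2i+1$ (see \cite{RW}). All these ranges end near degree $n/2$. Our main result is the following (see theorem \ref{mainTHM}):

\begin{theorem}\label{THMintro}
Assume that $n\geq 2$ and that $\cO^\times$ is infinite. Then $\SL_n(\A_F^S)$ acts trivially on $\Ht^i(A)$ for every torsion abelian group $A$ and every $i<2n-2$.
\end{theorem}

This answers the question above, for all $n$, whenever $\#S=2$. That case includes the rings $\Z[1/q]$ with $q$ prime, and the rings of integers of real quadratic, complex cubic and totally imaginary quartic fields.

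Low degree torsion also matters for modularity lifting. Calegari and Geraghty conjecture, as part of \cite[Conjecture B]{CG}, that the mod $p$ cohomology of $\PGL_n$ localized at a non-Eisenstein maximal ideal lies in the interval $[q_0,q_0+l_0]$ where cusp forms contribute. There are strong results of this type for Shimura varieties (see \cite{CS} and \cite{CT}), and Gholami \cite{Gholami} has studied $\GL_2$ over CM fields. For $n\geq3$ the only complete case that we know of is $\PGL_3$ over $\Q$, where $q_0=2$ and the congruence subgroup property suffices. Theorem \ref{THMintro} has the following consequence (see theorems \ref{THMHecke} and \ref{THMCG}):

\begin{theorem}\label{THMintro2}
Assume that $F$ is neither $\Q$ nor imaginary quadratic, and let $p$ be any prime. The mod $p$ cohomology of the locally symmetric spaces of $\GL_n$ and $\PGL_n$ over $F$, of any neat level and any weight, vanishes in degrees $i<2n-2$ after localization at a non-Eisenstein maximal ideal. If $F$ is real quadratic, the non-Eisenstein cohomology of $\PGL_3$ is concentrated in the degrees $[q_0,q_0+l_0]=[4,6]$.
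\end{theorem}

We also obtain that $p$-adically completed homology is finitely generated over $\Z_p$ below degree $2n-2$ (corollary \ref{CORcompleted}).

The proof extends the argument of Serre \cite{Serre} for $\SL_2$. He shows that a fixed power of a diagonal matrix of units centralizes the congruence kernel, by choosing matrix entries modulo which the order of a unit has bounded $\ell$-part. We replace matrices by pairs of flags in $F^n$. Each such pair is fixed by a split torus, and the pairs form the join of two Tits buildings, which has dimension $2n-3$. This join and the resulting bound $2n-2$ are familiar from the work of Rognes \cite{Rognes}, Galatius--Kupers--Randal-Williams \cite{GKRW} and Miller--Patzt--Wilson \cite{MPW} on fields.

In \S\ref{secComplexes} we show that cohomology below degree $2n-2$ is detected on those pairs whose torus is congruent to the diagonal one modulo $N$ and has no denominators at a certain thin set of primes. We use a general position argument of the kind found in \cite{vdK} and \cite{NS}. The vectors in general position are supplied by a sieve (\S\ref{secSieve}), and the thin set of primes can be chosen independently of $N$. Thanks to this uniformity, we obtain in \S\ref{secUnits} one non-zero element of the group algebra of the adelic diagonal torus that annihilates all of $\Ht^i(\F_p)$. In \S\ref{secMain} we show that such an identity forces the action to be trivial.

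\subsection{On the range of degrees and the assumption on units}

If $F$ is real quadratic, $\cO$ is its ring of integers and $n\in\{2,3\}$, the bound $2n-2$ is optimal. Indeed, the base change of a non-CM elliptic curve over $\Q$ and its symmetric square give non-Eisenstein classes in degrees $2$ and $4$ for large $p$. Over $\Z$ the same forms give classes in degrees $1$ and $2$, so the assumption on units cannot be dropped.

If $\#S\geq3$, our range stops short of the rank, and we prove nothing in the degrees $2n-2\leq i<(n-1)\#S$. Likewise, theorem \ref{THMintro2} gives only part of the conjecture of Calegari and Geraghty when $q_0>2n-2$.

\section{Setup and notation}

Let $d=[F:\Q]$, let $\fo_F$ be the ring of integers of $F$, and write $\Nm\fa$ for the norm of an ideal. We always assume that $n\geq2$ and $\#S\geq2$, and we fix a unit $\varepsilon\in\cO^\times$ of infinite order. For a prime $\fq$ of $\cO$ we write $\cO_\fq\subset F_\fq$ for the completions, and we put $\hat\cO=\prod_\fq\cO_\fq$.

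Let $G=\SL_n$, let $D\subset\GL_n$ be the diagonal torus and let $T=D\cap G$. We denote by $K_\fq(N)\subseteq G(\cO_\fq)$ the principal congruence subgroup of level $N$. The two standard flags
\[
\cF^+=\big(\langle e_1,\dots,e_i\rangle\big)_{0<i<n},\qquad \cF^-=\big(\langle e_{n-i+1},\dots,e_n\rangle\big)_{0<i<n}
\]
have common stabilizer $D$.

The group $\GL_n(F)$ acts on $\Ht^i(A)$ by conjugation, and $\Gamma(N)$ fixes the image of $H^i(\Gamma(N),A)$. By strong approximation, the action of $G(F)$ extends uniquely to a smooth action of $G(\A_F^S)$. On the image of $H^i(\Gamma(N),A)$, the group $G(\hat\cO)$ acts through $G(\cO/N)=G(\cO)/\Gamma(N)$. By density of $G(F)$, we have
\begin{equation}\label{eqconj}
(hgh^{-1})\phi=h(g(h^{-1}\phi)),\qquad h\in\GL_n(F),\quad g\in G(\A_F^S),\quad\phi\in\Ht^i(A).
\end{equation}

We fix a prime $p$ and write $k=\F_p$. We also fix an auxiliary prime $\ell$, which may be equal to $p$. For $e\geq1$ let
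\[
\cP_e:=\{q\mbox{ a rational prime}:\ q^{d!}\equiv1\pmod{\ell^e}\}.
\]
This set has density $\delta_e$ with $0<\delta_e\leq 2\,d!/\varphi(\ell^e)$, and its elements exceed $\ell^{e/d!}$.

\begin{definition}
A positive integer $N$ is \emph{admissible} if it is divisible by $\ell$ and by the residue characteristics of all finite places in $S$. Given $e$ and an admissible $N$, let $\fq\nmid N$ be a prime of $\cO$. We say that $\fq$ is \emph{critical} if it lies above a prime in $\cP_e$, and \emph{harmless} otherwise.
\end{definition}

There are infinitely many critical primes. Replacing $N$ by a power does not change these notions. If $\fq$ is harmless, then $\ell\nmid\Nm\fq$ and $\Nm\fq\not\equiv1\pmod{\ell^e}$. Hence
\begin{equation}\label{eqharmless}
\mbox{if $\fd$ is a product of powers of harmless primes, then $\ell^e$ does not divide the exponent of $(\cO/\fd)^\times$.}
\end{equation}

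\section{Linear forms without critical prime factors}\label{secSieve}

In this section we show that a bounded number of linear forms can simultaneously avoid all critical primes. It is essential that the exponent $e$ below depends neither on $N$ nor on the forms.

\begin{proposition}\label{propsieve}
For every $m\geq1$ there exists $e=e(F,\ell,m)$ with the following property. Let $N$ be admissible, let $a\in\cO^n$, and let $f_1,\dots,f_m:\cO^n\to\cO$ be linear forms, each of them non-zero modulo every critical prime. Then there exists $x\in a+N\cO^n$ such that no $f_i(x)$ is divisible by a critical prime.
\end{proposition}

We use the fundamental lemma of sieve theory in the following form (see \cite[Fundamental Lemma 6.3]{IK}). Suppose that we are given a finite set, and a subset $E_q$ of it for each prime $q$ in some set of primes. Let $\omega$ be a multiplicative function with $0\leq\omega(q)<1$, and let $M>0$. For $r$ a squarefree product of these primes, including $r=1$, write $\#\bigcap_{q\mid r}E_q=\omega(r)M+R_r$. Put $V(w)=\prod_{q<w}(1-\omega(q))$, and assume that
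\[
V(w_1)/V(w_2)\leq K\,(\log w_2/\log w_1)^{\kappa}\qquad\mbox{for all }2\leq w_1\leq w_2.
\]
Then there is $s_0=s_0(\kappa,K)\geq1$ such that, for $w\geq2$ and $L\geq w^{s_0}$, the number of elements lying in no $E_q$ with $q<w$ differs from $MV(w)$ by at most $\frac12MV(w)+\sum_{r\leq L}|R_r|$.

\begin{proof}[Proof of proposition \ref{propsieve}]
Write $\delta=\delta_e$. We take $e$ so large that $md\delta\leq1/4$ and all primes in $\cP_e$ exceed $2md$. One more condition on $\delta$ will appear at the end. Let $\cP$ be the set of primes in $\cP_e$ not dividing $N$. The critical primes correspond to the primes of $\fo_F$ above $\cP$.

\emph{Reduction to one variable.} The forms are non-zero, so there is $x_0\in a+N\cO^n$ with all $f_i(x_0)\neq0$. A vector space over a field with more than $m$ elements is not a union of $m$ hyperplanes. By the Chinese remainder theorem, there is then $y\in N\cO^n$ such that no $f_i(y)$ is divisible by a critical prime factor of $\prod_jf_j(x_0)$. Let $g_i(t)$ be the polynomial $f_i(x_0+ty)$, multiplied by a power of $N$ so that its coefficients lie in $\fo_F$. Each $g_i$ has degree at most one and is non-zero modulo every critical prime. It suffices to find $t\in\fo_F$ such that no $g_i(t)$ is divisible by a critical prime.

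For $q\in\cP$, let $\Omega_q\subseteq\fo_F/q$ be the set of classes $t$ such that some $g_i(t)$ is divisible by some $\fq\mid q$. Put $\omega(q)=q^{-d}\#\Omega_q$, so that $\omega(q)\leq md/q\leq1/2$. We have
\begin{equation}\label{eqV}
\frac{V(w_1)}{V(w_2)}\leq\exp\Big(2md\sum_{q\in\cP,\ w_1\leq q<w_2}\frac1q\Big).
\end{equation}
Thus the hypothesis of the fundamental lemma holds with $\kappa=2md$ and with $K$ depending only on $md$.

\emph{Sieving a coset of an ideal.} Fix a Euclidean norm on $F\otimes\R$, and let $B(R)$ be the ball of radius $R$ about the origin. We claim that there are positive constants $s\geq 1$, $Z_0$, $c_1$, $c_2$, depending only on $F$ and $m$, with the following property. Let $\fa\subseteq\fo_F$ be a non-zero ideal and let $t_0\in\fo_F$. Put $Z=R/(\Nm\fa)^{1/d}$ and $w=Z^{1/s}$. If $Z\geq Z_0$ and $\fa$ is coprime to all $q\in\cP$ with $q<w$, then
\begin{equation}\label{eqFL}
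c_1Z^dV(w)\leq\#\{t\in(t_0+\fa)\cap B(R):\ t\notin\Omega_q\mbox{ for all }q\in\cP,\ q<w\}\leq c_2Z^dV(w).
\end{equation}
Indeed, by Minkowski's theorem $\fa$ contains some $\alpha\neq0$ whose conjugates are all $O_F((\Nm\fa)^{1/d})$. Since $\alpha\fo_F\subseteq\fa$, the lattice $\fa$ has a fundamental domain of diameter $O_F((\Nm\fa)^{1/d})$. Hence, for $r\leq Z$, every coset of $r\fa$ has $c_F(Z/r)^d+O_F((Z/r)^{d-1})$ points in $B(R)$, where $c_F>0$. We may therefore apply the fundamental lemma with $M=c_FZ^d$, $R_r=O_F(rZ^{d-1})$, $L=Z^{1/3}$ and $s=3s_0$. The sum of the remainders is $O_F(Z^{d-1/3})$, while $V(w)\gg_{m,d}(\log Z)^{-2md}$. This proves the claim.

\emph{The large primes.} Now let $R\to\infty$, with $e$, $N$ and the $g_i$ fixed. Put $X=R^d$ and $z=R^{1/s}$. Let $\cS$ be the set of $t\in\fo_F\cap B(R)$ that avoid $\Omega_q$ for all $q<z$. By \eqref{eqFL} we have $\#\cS\geq c_1XV(z)$. By \eqref{eqV} and Mertens' theorem in arithmetic progressions, there is $w_0=w_0(e)$ such that
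\begin{equation}\label{eqV2}
V(w)\leq2\,(\log z/\log w)^{1/2}\,V(z)\qquad\mbox{for }w_0\leq w\leq z.
\end{equation}
In particular $V(z)\gg(\log X)^{-1/2}$, so that $X/\log X=o(XV(z))$.

We bound the number of $t\in\cS$ for which some $g_i(t)$ is divisible by a critical prime $\fq$. Such a prime lies above some $q\geq z$. There are at most $m$ values of $t$ for which some $g_i(t)$ vanishes, and for all other values we have $\Nm\fq=O(X)$. Given $i$ and $\fq$, the element $t$ lies in a single coset of $\fq$, which has $O(X/\Nm\fq+1)$ points in $B(R)$. Choose a constant $X_0\geq\max(2,Z_0^d,w_0^{sd})$. The primes $\fq$ of residue degree at least two contribute $O(X/z+X^{1/2})$. The primes of degree one with $q>X/X_0$ contribute $O(X/\log X)$. Both quantities are $o(XV(z))$.

There remain the primes of degree one with $z\leq q\leq X/X_0$. For these we apply \eqref{eqFL} to $\fa=\fq$. This is allowed, because $Z=(X/q)^{1/d}\geq Z_0$ and $w_0\leq w\leq z\leq q$. By \eqref{eqV2}, their total contribution is at most
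\[
2mdc_2\,XV(z)\cdot\Sigma,\qquad \Sigma:=\sum_{q\in\cP,\ z\leq q\leq X/X_0}\frac1q\Big(\frac{\log X}{\log(X/q)}\Big)^{1/2}.
\]
Divide this range into the intervals $(X/2^{j+1},X/2^j]$ with $1\leq j\leq\log_2X$. By the prime number theorem in arithmetic progressions, for large $R$ the sum of $1/q$ over the primes of the range in any one interval is at most $2\delta/\log z=2\delta sd/\log X$. Hence
\[
\Sigma\leq\frac{2\delta sd}{(\log X)^{1/2}}\sum_{1\leq j\leq\log_2X}(j\log2)^{-1/2}\leq6\delta sd.
\]
Our last condition on $e$ is $12c_2msd^2\delta<c_1/2$, which involves only $F$, $\ell$ and $m$. Under this condition, for large $R$ some $t\in\cS$ has the required property.
\end{proof}

\section{Complexes of vectors and flags}\label{secComplexes}

Define integers $b_j$ by $b_{-1}=1$ and $b_j=(j+1)(1+b_{j-1})+2n-2$. Put $b=b_{2n-4}$. From now on we fix
\[
e=e(F,\ell,2^b)
\]
as in proposition \ref{propsieve}. In this section $N$ is any admissible integer.

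\subsection{Vectors in general position}

We say that a family of vectors in $\cO^n$ is \emph{independent} if it is linearly independent modulo every critical prime. Such a family is also linearly independent over $F$.

\begin{lemma}\label{lemadd}
Let $E\subset\cO^n$ be a set of at most $b$ vectors, let $a\in\cO^n$, and let $N'$ be a positive power of $N$. There exists $x\in a+N'\cO^n$ such that, for every independent subset $\sigma\subseteq E$ with $0\leq\#\sigma\leq n-1$, the family $(\sigma,x)$ is independent.
\end{lemma}
\begin{proof}
For each such $\sigma$ we find a linear form $f_\sigma$ that vanishes on $\sigma$ and is non-zero modulo every critical prime. If $\#\sigma=n-1$, take $f_\sigma=\det(\sigma,\cdot)$. Otherwise, the forms vanishing on $\sigma$ are a direct summand of rank at least two in the dual of $\cO^n$. By Steinitz's theorem this module has a free direct summand of rank one, and we let $f_\sigma$ be a generator. Now apply proposition \ref{propsieve} to these at most $2^b$ forms.
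\end{proof}

The next lemma provides congruence conditions that keep flags close to the standard ones.

\begin{lemma}\label{lemtube}
There exist vectors $a_j^+,a_j^-\in\cO^n$, for $1\leq j\leq n-1$, and a positive power $N'$ of $N$ with the following property. Let $x_1,\dots,x_{n-1}\in\cO^n$ be congruent modulo $N'$ to the $a_j^+$ taken in any order. Let $y_1,\dots,y_{n-1}\in\cO^n$ be congruent modulo $N'$ to the $a_j^-$ taken in any order. Then the spaces $\langle x_1,\dots,x_i\rangle$ and $\langle y_1,\dots,y_i\rangle$ form a pair of complete flags, and this pair lies in $K_\fq(N)\cdot(\cF^+,\cF^-)$ for every prime $\fq\mid N$ of $\cO$.
\end{lemma}
\begin{proof}
The orbit map from $G(F_\fq)$ to pairs of flags is a submersion, because the two opposite Borel subalgebras span the Lie algebra. Hence $K_\fq(N)\cdot(\cF^+,\cF^-)$ is open.

Let $\pi$ be a power of $N$. Put $a_j^+=(1,j\pi,\dots,(j\pi)^{n-1})$, and let $a_j^-$ have the same coordinates in reverse order. Consider any $i$ of the vectors $a_j^+$. The Pl\"ucker coordinate of their span at $r_1<\dots<r_i$ is $\pi^{\sum(r_h-1)}$ times an integer independent of $\pi$. At $(1,\dots,i)$ this integer is a non-zero Vandermonde determinant. Thus the span tends to $\langle e_1,\dots,e_i\rangle$ as $\pi\to0$ in $F_\fq$. The same argument applies to the $a_j^-$. So for a large power $\pi$ the conclusion holds for the vectors $a_j^\pm$ themselves, in all orders. By continuity it holds for all vectors close enough to them at the primes dividing $N$.
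\end{proof}

We fix such $a_j^\pm$ and $N'$, and we call the $2n-2$ pairs $(\pm,j)$ \emph{labels}.

\begin{definition}
Let $W$ be the following simplicial complex. A vertex is a label $(\pm,j)$ together with a vector in $a_j^\pm+N'\cO^n$ that is non-zero modulo every critical prime. A set of vertices is a simplex if its labels are distinct and every subfamily of at most $n$ of its vectors is independent.
\end{definition}

The group $\Gamma(N')$ acts on $W$ and preserves labels.

\begin{proposition}\label{propW}
Every simplex of $W$ is contained in one that carries all $2n-2$ labels. The reduced integral homology of $W$ vanishes in degrees $j\leq2n-4$.
\end{proposition}
\begin{proof}
The first assertion follows by repeated use of lemma \ref{lemadd}, since $b\geq2n-2$.

Let $E$ be a set of vertices with $\#E+2n-2\leq b$. We add one new vertex for each label, one at a time, applying lemma \ref{lemadd} each time to all the vectors present so far. Let $E'$ be the set of new vertices. It is disjoint from $E$, because each new vector is independent of each old one. Let $\sigma\subseteq E$ be a simplex, possibly empty, and let $\tau\subseteq E'$ use no label of $\sigma$. By induction on $\#\tau$, the union $\sigma\cup\tau$ is a simplex. These unions form a subcomplex $W_E$.

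Filter the augmented chain complex of $W_E$ by $\#\sigma$. The graded piece attached to $\sigma$ is a shift of the augmented chain complex of the full simplex on the labels missing from $\sigma$. It is exact unless no label is missing, and in that case it lies in degree $2n-3$. Consequently, every cycle of degree at most $2n-4$ with vertices in $E$ bounds a chain with vertices in $E\cup E'$.

To treat cycles of arbitrary size, we build a contracting homotopy one simplex at a time. For each oriented $j$-simplex $\sigma$ with $-1\leq j\leq2n-4$, we define a $(j+1)$-chain $h(\sigma)$ that involves at most $b_j$ vertices and satisfies
\[
\partial h(\sigma)=\sigma-h(\partial\sigma).
\]
Let $h(\emptyset)$ be any vertex. If $j\geq0$ and $h$ is defined in lower degrees, then $\sigma-h(\partial\sigma)$ is a cycle involving at most $(j+1)(1+b_{j-1})$ vertices. By the previous paragraph it bounds a chain $h(\sigma)$ involving at most $b_j\leq b$ vertices. Thus $\partial h+h\partial$ is the identity in degrees at most $2n-4$, as required.
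\end{proof}

\subsection{Pairs of flags}

Let $\cT$ be the Tits building of $F^n$. A simplex of the join $\cT\ast\cT$ is a pair of partial flags, not both empty. Its \emph{type} is the pair of sets of dimensions occurring in the two flags. Let $\cG$ be the set of $g\in\GL_n(F)$ such that
\[
g\in K_\fq(N)D(F_\fq)\quad\mbox{for all }\fq\mid N,\qquad\quad g\in\GL_n(\cO_\fq)D(F_\fq)\quad\mbox{for all critical }\fq.
\]
There is no condition at the harmless primes.

\begin{definition}
Let $Y\subseteq\cT\ast\cT$ be the subcomplex formed by the faces of the simplices $g\cdot(\cF^+,\cF^-)$ with $g\in\cG$.
\end{definition}

Since $T(\cO)$ normalizes each $K_\fq(N)$, the group $\Delta(N):=\Gamma(N)T(\cO)$ acts on $Y$. It preserves types.

\begin{lemma}\label{lemmap}
There is a $\Gamma(N')$-equivariant simplicial map from a subdivision of $W$ to $Y$.
\end{lemma}
\begin{proof}
Let $W^\pm\subset W$ be the full subcomplex on the vertices whose label has sign $\pm$. Then $W\subseteq W^+\ast W^-$, and the barycentric subdivisions of $W^+$ and $W^-$ induce a subdivision of $W$. Its vertices are the non-empty simplices of $W^+$ and of $W^-$. We send each of them to the span of its vectors, in the first or second copy of $\cT$ respectively. This defines an equivariant simplicial map to $\cT\ast\cT$.

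By proposition \ref{propW}, the image of any simplex is a face of a pair of complete flags
\[
V_i=\langle x_1,\dots,x_i\rangle,\qquad V_i'=\langle y_1,\dots,y_i\rangle,
\]
where the $x_i$ and $y_i$ are as in lemma \ref{lemtube} and form a simplex of $W$. For $0<i<n$ the family $x_1,\dots,x_i,y_1,\dots,y_{n-i}$ is independent, so the flags are opposite. Put $V_n=V_n'=F^n$, and choose $g\in\GL_n(F)$ whose $i$-th column spans $V_i\cap V'_{n-i+1}$. The pair of flags is $g\cdot(\cF^+,\cF^-)$, and we have to show that $g\in\cG$.

The condition at $\fq\mid N$ follows from lemma \ref{lemtube}. Let $\fq$ be critical, and let $M_i$ and $M_i'$ be the intersections of $\cO_\fq^n$ with $V_i\otimes F_\fq$ and $V_i'\otimes F_\fq$. By independence, $\cO_\fq^n=M_i\oplus M'_{n-i}$ for all $i$. Hence $M_i=M_{i-1}\oplus(M_i\cap M'_{n-i+1})$. It follows that suitable multiples of the columns of $g$ form a basis of $\cO_\fq^n$, which is the condition at $\fq$.
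\end{proof}

\begin{proposition}\label{propdetect}
Let $i\leq2n-3$. Every class in the kernel of the map to equivariant cohomology
\[
H^i(\Gamma(N),k)\longrightarrow H^i_{\Gamma(N)}(Y,k)
\]
has image zero in $\Ht^i(k)$.
\end{proposition}
\begin{proof}
By lemma \ref{lemmap}, the restriction of such a class to $\Gamma(N')$ vanishes in $H^i_{\Gamma(N')}(W,k)$. By proposition \ref{propW}, we have $H^0(W,k)=k$ and $H^j(W,k)=0$ for $1\leq j\leq2n-4$. The spectral sequence
\[
H^r(\Gamma(N'),H^j(W,k))\Longrightarrow H^{r+j}_{\Gamma(N')}(W,k)
\]
then shows that $H^i(\Gamma(N'),k)\to H^i_{\Gamma(N')}(W,k)$ is injective.
\end{proof}

\section{The action of the units}\label{secUnits}

In this section we construct an element that annihilates $\Ht^i(k)$. We begin with a uniform bound for the action on the cohomology of stabilizers.

\begin{lemma}\label{lemstab}
There is a positive integer $c=c(d,n,p)$ with the following property. Let $H$ be a group, and let $U\subseteq H$ be a normal subgroup isomorphic to a subgroup of $\Q^{dn^2}$. Let $\gamma$ be an automorphism of $H$ that preserves $U$ and is the identity on $H/U$. Then $\gamma^c$ acts trivially on $H^j(H,k)$ for $j\leq2n-3$.
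\end{lemma}
\begin{proof}
The group $U$ is a directed union of free abelian groups of rank at most $dn^2$. Hence $H_\ast(U,k)$, and therefore $H^\ast(U,k)$, has total dimension at most $r=2^{dn^2}$. Let $c_0=\#\GL_r(k)$. Then $\gamma^{c_0}$ acts trivially on $H^\ast(U,k)$, and so on the second page of the Hochschild--Serre spectral sequence. It follows that $(\gamma^{c_0}-1)^{j+1}$ annihilates $H^j(H,k)$. Since $k$ has characteristic $p$, we can take $c=c_0p^{2n}$.
\end{proof}

For $1\leq a\leq n-1$, consider the cocharacter of $T$
\[
\lambda_a(t)=\diag(\underbrace{t^{n-a},\dots,t^{n-a}}_{a},\underbrace{t^{-a},\dots,t^{-a}}_{n-a}).
\]
Let $u\in\hat\Z$ have component $\ell^e$ at $\ell$ and component $0$ at every other prime. We define
\begin{equation}\label{eqPi}
\eta:=\varepsilon^{cu}\in\hat\cO^\times,\qquad z_a:=\lambda_a(\eta)\in T(\hat\cO),\qquad \Pi:=\prod_{a=1}^{n-1}(z_a-1)^{2n-2}\in k[T(\hat\cO)].
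\end{equation}
None of these elements depends on a level.

\begin{proposition}\label{propPi}
The element $\Pi$ annihilates $\Ht^i(k)$ for all $i\leq2n-3$.
\end{proposition}
\begin{proof}
Admissible levels are cofinal, so we fix an admissible $N$ and use the complex $Y$ attached to it. Consider the spectral sequence
\[
E_1^{r,j}=\prod_\sigma H^j(\Gamma(N)_\sigma,k)\Longrightarrow H^{r+j}_{\Gamma(N)}(Y,k),
\]
where $\sigma$ runs over representatives of the $\Gamma(N)$-orbits of $r$-simplices and $\Gamma(N)_\sigma$ is the stabilizer. No orientation characters occur, because types are preserved. The abelian group $\Delta(N)/\Gamma(N)\subseteq T(\cO/N)$ acts on this spectral sequence, compatibly with its action on $H^\ast(\Gamma(N),k)$. It contains the reduction of each $z_a$.

The page $E_1$ is a finite direct sum indexed by types. We claim that on each summand one of the $z_a$ acts trivially. Let $\sigma_0$ be the face of $(\cF^+,\cF^-)$ of the given type, and choose one of its subspaces. This subspace is $\langle e_1,\dots,e_a\rangle$ or $\langle e_{a+1},\dots,e_n\rangle$ for some $a$. Let $P\subset\GL_n(F)$ be its stabilizer, with unipotent radical $U_P\simeq F^{a(n-a)}$. The cocharacter $\lambda_a$ fixes $\sigma_0$ and is central in $P/U_P$.

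Let $\sigma=g\sigma_0$, with $g\in\cG$, be a simplex of this type. Since $g\in\GL_n(\cO_\fq)$ for almost all $\fq$, there is a product $\fd$ of powers of harmless primes such that
\[
g\,\fd\,\mathrm{M}_n(\cO_\fq)\,g^{-1}\subseteq\mathrm{M}_n(\cO_\fq)\qquad\mbox{for every harmless }\fq.
\]
Choose an integer $t$ congruent to $u$ modulo the exponent of $(\cO/N\fd)^\times$. By \eqref{eqharmless}, the exponent of $(\cO/\fd)^\times$ divides $u$ in $\hat\Z$. Hence $\varepsilon^t\equiv1\pmod\fd$ and $\varepsilon^{ct}\equiv\eta\pmod N$. Put
\[
\gamma:=g\lambda_a(\varepsilon^t)g^{-1}\in G(F).
\]
This matrix is integral at the harmless primes by the choice of $\fd$. At a critical prime it is a $\GL_n(\cO_\fq)$-conjugate of $\lambda_a(\varepsilon^t)$. At a prime dividing $N$ it is a $K_\fq(N)$-conjugate of $\lambda_a(\varepsilon^t)$. Therefore $\gamma\in\Delta(N)$ and $\gamma^c\equiv z_a\pmod N$.

Since $\gamma$ fixes $\sigma$, the element $z_a$ preserves the $\Gamma(N)$-orbit of $\sigma$, and it acts on the factor $H^j(\Gamma(N)_\sigma,k)$ as conjugation by $\gamma^c$. Conjugation by $\gamma$ preserves $U=\Gamma(N)_\sigma\cap gU_Pg^{-1}$ and is the identity on $\Gamma(N)_\sigma/U$. By lemma \ref{lemstab}, the action of $z_a$ on this factor is trivial for $j\leq2n-3$. This proves the claim in the degrees that concern us.

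Thus $\prod_a(z_a-1)$ annihilates $E_1^{r,j}$ for $r+j=i$. The induced filtration of $H^i_{\Gamma(N)}(Y,k)$ has at most $i+1\leq2n-2$ graded pieces, so $\Pi$ annihilates this group. By proposition \ref{propdetect}, $\Pi$ annihilates the image of $H^i(\Gamma(N),k)$ in $\Ht^i(k)$.
\end{proof}

\section{Triviality of the action and vanishing theorems}\label{secMain}

\subsection{Invariant ideals in group algebras}

The following lemma belongs to a known circle of results on invariant ideals (compare \cite{BE}). We include a proof.

\begin{lemma}\label{lemideal}
Let $U\neq0$ be a finite-dimensional vector space over a field $E$ of characteristic zero. Let $I\neq0$ be an ideal of the group algebra $k[U]$ that is stable under $\GL_E(U)$. Then $[x]-1\in I$ for some $x\neq0$.
\end{lemma}
\begin{proof}
We may assume that $I$ is proper. Take $\sum_{i=0}^r\alpha_i[x_i]\in I$ with distinct $x_i$ and $\alpha_0\neq0$. Scaling by positive integers shows that $\sum_i\alpha_i[x_i]^j\in I$ for all $j\geq1$. Hence $\sum_i\alpha_iQ([x_i])\in I$ for every polynomial $Q$ over $k[U]$ with no constant term. Taking $Q(X)=X\prod_{i\geq1}(X-[x_i])$ and dividing by a unit, we obtain
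\[
\prod_{i=1}^r([y_i]-1)\in I,\qquad y_i=x_i-x_0\neq0.
\]

Let $\mathfrak{P}\supseteq I$ be a prime ideal, and consider the subgroup $B=\{x\in U:[x]-1\in\mathfrak{P}\}$. For every $h\in\GL_E(U)$, some $h(y_i)$ lies in $B$. Thus $\GL_E(U)$ is covered by the additive subgroups $M_i=\{h\in\End_E(U):h(y_i)\in B\}$. For any endomorphism $h$, one of the $h-j$ with $0\leq j\leq\dim U$ is invertible. So $\End_E(U)$ is a finite union of cosets of the $M_i$. By B.~H.~Neumann's lemma \cite{Neumann}, in any covering of a group by finitely many cosets one of the subgroups has finite index. As $\End_E(U)$ is divisible, some $M_i$ equals $\End_E(U)$, and therefore $B=U$.

This holds for every $\mathfrak{P}$, so each $[x]-1$ lies in the radical of $I$. Hence $[p^jx]-1=([x]-1)^{p^j}\in I$ for large $j$.
\end{proof}

\subsection{The adelic action}

\begin{theorem}\label{mainTHM}
For every torsion abelian group $A$ and every $i<2n-2$, the group $G(\A_F^S)$ acts trivially on $\Ht^i(A)$.
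\end{theorem}
\begin{proof}
Assume first that $A=k$. Let $J\subseteq k[G(\A_F^S)]$ be the annihilator of $\Ht^i(k)$, which is a two-sided ideal. Fix a place $v\notin S$. We apply the previous sections with $\ell$ equal to the residue characteristic of $v$. By proposition \ref{propPi}, we have $\Pi\in J$.

The element $\varepsilon^{\Nm v-1}$ lies in the pro-$\ell$ group of principal units at $v$. Hence $\eta_v^{\Nm v-1}=\varepsilon^{(\Nm v-1)c\ell^e}$, and $\eta_v$ has infinite order. Let $Z$ be the group generated by the $z_a$. Let $U\simeq F_v^{n-1}$ be the subgroup of $G(F_v)$ of unipotent matrices that differ from the identity only in the first row. It is normalized by $Z$. The $a$-th simple root takes the value $\eta_v^{nr_a}$ on the $v$-component of $\prod_jz_j^{r_j}$, and a diagonal matrix that centralizes $U$ is scalar. Therefore $Z$ is free abelian on the $z_a$ and acts faithfully on $U$. In particular, $\Pi$ is a non-zero element of
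\[
J\cap k[UZ],\qquad k[UZ]=\bigoplus_{z\in Z}k[U]z.
\]

Choose a non-zero $\xi=\sum_z\xi_zz$ in this intersection with as few non-zero coefficients $\xi_z\in k[U]$ as possible. After multiplying on the right by an element of $Z$, we may assume that $\xi_1\neq0$. Suppose that $\xi_{z'}\neq0$ for some $z'\neq1$, and take $x\in U$ that does not commute with $z'$. Then
\[
x\xi-\xi x=\sum_z\xi_z\,(x-zxz^{-1})\,z
\]
lies in $J$ and has fewer terms. It is non-zero, since $U$ is torsion-free abelian and so $k[U]$ is a domain. This is a contradiction. Hence $I:=J\cap k[U]$ is non-zero.

By \eqref{eqconj}, the ideal $J$ is stable under conjugation by $\GL_n(F)$. We have $\GL_n(F_v)=\GL_n(F)\,F_v^\times\,G(F_v)$, because $F^\times$ is dense in $F_v^\times$ and $n$-th powers form an open subgroup. It follows that $J\cap k[G(F_v)]$ is stable under $\GL_n(F_v)$, and so $I$ is stable under $\GL_{F_v}(U)$. By lemma \ref{lemideal}, a non-trivial unipotent element of $G(F_v)$ acts trivially on $\Ht^i(k)$. Every proper normal subgroup of $G(F_v)$ is central, so all of $G(F_v)$ acts trivially. The groups $G(F_v)$ with $v\notin S$ generate a dense subgroup of $G(\A_F^S)$ and the action is smooth. This proves the theorem for $A=\F_p$, for every $p$.

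The group $G(F)$ is perfect, so it acts trivially on any extension of two trivial modules. The long exact sequence then gives the result for all finite $A$. The general case follows by passing to direct limits, since $S$-arithmetic subgroups of $G$ are of type $\mathrm{FP}_\infty$ \cite{BS}.
\end{proof}

For the rest of the paper, $S$ is the set of infinite places. Thus $\cO=\fo_F$, and $F$ is neither $\Q$ nor imaginary quadratic. We write $\A_f$ for the finite ad\`eles.

\begin{corollary}\label{CORcompleted}
Let $M$ be prime to $p$ and let $i<2n-2$. The completed homology $\varprojlim_rH_i(\Gamma(Mp^r),\Z_p)$ is a finitely generated $\Z_p$-module, on which $G(F\otimes\Q_p)$ acts trivially.
\end{corollary}
\begin{proof}
Let $K^p$ be the principal congruence subgroup of level $M$ in $\prod_{\fq\nmid p}G(\cO_\fq)$. There is a $G(F\otimes\Q_p)$-equivariant spectral sequence
\[
H^r(K^p,\Ht^j(\Q_p/\Z_p))\Longrightarrow\varinjlim_sH^{r+j}(\Gamma(Mp^s),\Q_p/\Z_p),
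\]
and its abutment is the Pontryagin dual of completed homology. The group $G(F\otimes\Q_p)$ is perfect, so it acts trivially in degree $i$ by theorem \ref{mainTHM}. Completed homology is finitely generated over the Iwasawa algebra of $G(\fo_F\otimes\Z_p)$ (see \cite{CEsurvey}). It is therefore finitely generated over $\Z_p$.
\end{proof}

\subsection{Hecke eigenvalues}

Let $K\subset\GL_n(\A_f)$ and $\bar K\subset\PGL_n(\A_f)$ be neat compact open subgroups. Let $K_\infty$ and $\bar K_\infty$ be maximal compact subgroups at infinity, and consider the manifolds
\[
X_K=\GL_n(F)\backslash\GL_n(\A_F)/\R^\times K_\infty K,\qquad \bar X_{\bar K}=\PGL_n(F)\backslash\PGL_n(\A_F)/\bar K_\infty\bar K.
\]
A finite-dimensional smooth $\bar\F_p$-representation $V$ of $K$ or $\bar K$ defines a local system. This includes the reductions of all algebraic weights. Let $\Sigma$ be a finite set of primes, containing those above $p$, outside which the level is standard and acts trivially on $V$. The spherical Hecke algebra
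\[
\T=\bar\F_p[T_{\fq,1},\dots,T_{\fq,n-1},T_{\fq,n}^{\pm1}:\ \fq\notin\Sigma]
\]
acts on cohomology. We write $\deg:\T\to\bar\F_p$ for its character on the trivial representation. Let $\theta:\T\to\bar\F_p$ be a homomorphism. We call $\fm=\ker\theta$ \emph{non-Eisenstein} if there is a continuous irreducible $\bar\rho:\Gal(\bar F/F)\to\GL_n(\bar\F_p)$ such that, for almost all $\fq$,
\begin{equation}\label{eqcharpoly}
\det(X-\bar\rho(\mathrm{Frob}_\fq))=X^n+\sum_{j=1}^n(-1)^j\,\Nm\fq^{j(j-1)/2}\,\theta(T_{\fq,j})X^{n-j}.
\end{equation}

\begin{theorem}\label{THMHecke}
Let $i<2n-2$, and assume that $\theta$ occurs in $H^i(X_K,V)$ or in $H^i(\bar X_{\bar K},V)$. Then for almost all $\fq$ there is $c_\fq\in\bar\F_p^\times$ such that
\[
\theta(T_{\fq,j})=c_\fq^j\deg(T_{\fq,j}),\qquad1\leq j\leq n.
\]
In particular, both groups vanish after localization at any non-Eisenstein maximal ideal.
\end{theorem}
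\begin{proof}
Let $\T_0\subset\T$ be the span of the double cosets whose determinant is a unit. It is the spherical Hecke algebra of $G$. Let $\theta_0$ be the restriction of $\theta$ to $\T_0$. We first show that $\theta_0=\deg$ at almost all primes. Suppose that this fails. In what follows we enlarge $\Sigma$ whenever the level is raised, and we say that $\theta_0$ \emph{occurs} in a module if the localization at $\ker\theta_0$ is non-zero for some such $\Sigma$.

We claim that $\theta_0$ does not occur in $H^j(\Gamma,\bar\F_p)$ for any congruence subgroup $\Gamma\subset G(F)$ and any $j<2n-2$. We argue as in \cite[\S4]{CE}. Take a counterexample with $j$ minimal, and an eigenvector $\phi\neq0$. Let $\Gamma'\subseteq\Gamma$ be a normal congruence subgroup. By the minimality of $j$, the localized Hochschild--Serre spectral sequence shows that $\phi$ has non-zero restriction to $\Gamma'$. Hence $\phi$ is non-zero in $\Ht^j(\bar\F_p)$. There a Hecke operator acts on $\phi$ as a sum of translates, and so by its degree, by theorem \ref{mainTHM}. This contradicts our supposition and proves the claim.

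We now pass to $X_K$. By the Hochschild--Serre spectral sequence, we may shrink $K$ and assume that $V=\bar\F_p$, possibly lowering $i$. Then $H^\ast(X_K,\bar\F_p)=H^\ast(\GL_n(F),M)$, where $M$ is the space of all functions $\GL_n(\A_f)/K\to\bar\F_p$ and $\T$ acts through $M$. By strong approximation and Shapiro's lemma, $H^j(G(F),M)$ is a product of cohomology groups of congruence subgroups, indexed by $\A_f^\times/\det K$. The algebra $\T_0$ preserves each factor. The group $\GL_n(F)$ commutes with $\T_0$ and permutes the factors with finitely many orbits. By the claim, a single element of $\T_0\setminus\ker\theta_0$ annihilates $H^j(G(F),M)$ for all $j<2n-2$. By the spectral sequence of $G(F)\subset\GL_n(F)$, a power of this element annihilates $H^i(X_K,\bar\F_p)$. This contradicts the occurrence of $\theta$.

For $\bar X_{\bar K}$ we use instead the normal subgroup $G(F)/\mu_n(F)$ of $\PGL_n(F)$. The stabilizers are now the groups $\Gamma/\mu_n(F)$, with $\Gamma$ a congruence subgroup containing $\mu_n(F)$. Each contains a smaller congruence subgroup as a normal subgroup of finite index. So the claim holds for them by Hochschild--Serre, and the same argument applies.

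Thus $\theta_0=\deg$ at almost every $\fq$. For $1\leq j\leq n$, the elements $T_{\fq,j}^nT_{\fq,n}^{-j}$ lie in $\T_0$. More precisely, the local Hecke algebra is graded by giving $T_{\fq,j}$ weight $j$, and its part in $\T_0$ is the part of weight zero. The grading defines an action of $\mathbb{G}_m$ on the spectrum. All stabilizers are finite because $T_{\fq,n}$ is invertible, so all orbits are closed. Invariants of a torus separate closed orbits. Hence $\theta$ and $\deg$ lie in the same orbit, which is the first assertion.

Finally, suppose that $\ker\theta$ is non-Eisenstein. By the $q$-binomial theorem, the polynomial \eqref{eqcharpoly} equals $\prod_{j=0}^{n-1}(X-c_\fq\Nm\fq^j)$. By Chebotarev's theorem, every element of $H=\bar\rho(\Gal(\bar F/F(\mu_p)))$ has a single eigenvalue. So the finite group $H$ is a $p$-group modulo scalars, and it is the product of a group of scalars with its unique Sylow $p$-subgroup. This Sylow subgroup is normal in the image of $\bar\rho$ and has non-zero fixed vectors. By irreducibility it is trivial. The image of $\bar\rho$ is then cyclic modulo scalars, hence abelian. This is impossible for an irreducible representation of dimension $n\geq2$.
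\end{proof}

\subsection{The vanishing conjecture for $\PGL_3$ over real quadratic fields}

To pass from low degrees to high degrees we need a theorem of Newton and Thorne \cite[Theorem 4.2]{NT}: if $F$ is totally real or CM and $K=\prod_\fq K_\fq$ is neat, then the mod $p$ cohomology of the Borel--Serre boundary $\partial X_K$ vanishes after localization at a non-Eisenstein maximal ideal. Their result rests on the Galois representations of Scholze \cite{Scholze}. This is the only place where we use the existence of Galois representations.

\begin{theorem}\label{THMCG}
Let $F$ be real quadratic, let $n=3$, and let $\fm$ be a non-Eisenstein maximal ideal. Then, for every prime $p$, every neat $\bar K$ and every $V$ as above,
\[
H^i(\bar X_{\bar K},V)_\fm=0\qquad\mbox{for }i\notin\{4,5,6\}.
\]
\end{theorem}
\begin{proof}
For $i\leq3$ this is theorem \ref{THMHecke}.

We next check that the boundary $\partial\bar X_{\bar K}$ has no non-Eisenstein cohomology. Choose a neat $K=\prod_\fq K_\fq$ that is normal in the preimage of $\bar K$ and acts trivially on $V$. The map $X_K\to\bar X_{\bar K}$ is the composite of a principal circle bundle $X_K\to X'$, coming from the centre at infinity, and a finite Galois covering $X'\to\bar X_{\bar K}$. Both maps extend to the Borel--Serre boundaries and are compatible with the Hecke operators outside a finite set of primes. By the Gysin sequence, the lowest non-zero group $H^j(\partial X',\bar\F_p)_\fm$, if there were one, would inject into $H^j(\partial X_K,\bar\F_p)_\fm=0$. So all these groups vanish, and Hochschild--Serre gives $H^\ast(\partial\bar X_{\bar K},V)_\fm=0$.

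The manifold $\bar X_{\bar K}$ has dimension $10$, and it is orientable because $\PGL_3(\R)$ is connected. By Poincar\'e duality, $H^i(\bar X_{\bar K},V)_\fm$ is dual to $H_c^{10-i}(\bar X_{\bar K},V^\vee)_{\fm^\vee}$, where $\fm^\vee$ is obtained from $\fm$ by inverting double cosets. The ideal $\fm^\vee$ is attached to a cyclotomic twist of $\bar\rho^\vee$, so it is non-Eisenstein. By the previous paragraph,
\[
H_c^{10-i}(\bar X_{\bar K},V^\vee)_{\fm^\vee}=H^{10-i}(\bar X_{\bar K},V^\vee)_{\fm^\vee}.
\]
For $i\geq7$ this group vanishes by theorem \ref{THMHecke}.
\end{proof}

\end{document}
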